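# Approach to Planck's law for a closed system of atoms and photons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matter and radiation in a closed cavity are expected to reach thermal equilibrium, with the photons distributed according to Planck's law. Rigorous work on spin-boson models has mostly concerned a small system and an infinite field of prescribed temperature. We treat a closed system whose temperature is produced by the dynamics: $N$ finite-level atoms, coupled linearly to $N$ photon modes through a Gaussian random matrix. After the limit $N\to\infty$, and at fixed small coupling $\lambda$, we prove that Einstein's rate equations hold for all times with an error $O(\lambda^2)$. We also prove that the two-time correlation functions converge, as $t\to\infty$, to limits that satisfy the KMS condition and depend on the initial state only through its energy. The initial state can be far from equilibrium, for example hot atoms in a dark cavity.

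## 1 Model and result

### 1.1 Introduction

De Roeck and Kupiainen [9] proved that a finite-level atom, weakly coupled to a massless field, relaxes to a stationary state. They presented this as a step towards deriving irreversible behavior from Hamiltonian dynamics. Their photon bound led to asymptotic completeness for that model [7, 11]. At positive temperature, the corresponding result is return to equilibrium [13, 2, 8].

#### 1.1.1 Approach to equilibrium

In these works the field is a reservoir. One atom cannot change its temperature, so equilibrium is already present in the initial state. With a macroscopic number of atoms there is no reservoir. Emitted photons are reabsorbed, and the photon distribution is itself an unknown. This is the situation considered by Einstein [10], and the question is whether the Schrödinger equation drives the system to Planck's law.

#### 1.1.2 Kinetic theory

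Einstein's equations and related kinetic models are usually postulated [16, 14]. Derivations of kinetic equations from many-body dynamics typically take $\lambda\to0$ on a bounded interval of kinetic time; see [6, 15] for recent results. They do not describe $t\to\infty$ at fixed $\lambda$. In another direction, thermalization has been proved for lattice models with a random perturbation acting on the whole many-body space [20].

Our model has the usual interaction, in which one atom absorbs or emits one photon. The randomness is in the mode amplitudes at the atoms. Such models, and the mean-field equations of Section 2, are familiar in physics [18, 4, 12, 1]. We know of no earlier proof that a closed system of atoms and photons thermalizes at fixed coupling.

### 1.2 Setup

An atom has levels $0=e_0<e_1<\dots<e_{d-1}$, and $e=(e_1,\dots,e_{d-1})$ is its *type*. A *transition* is a pair $b=(\alpha,\gamma)$ with $\alpha>\gamma$. We put $\varepsilon_b=e_\alpha-e_\gamma$ and $c_b=|\gamma\rangle\langle\alpha|$. For $N$ atoms of types $e^j$ and $N$ modes of frequencies $\omega_k$, the Hamiltonian is

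$$H_N=\sum_{j,\alpha}e^j_\alpha|\alpha\rangle\langle\alpha|_j+\sum_k\omega_ka_k^*a_k+\frac{\lambda}{\sqrt N}\sum_{j,k,b}\big(g_{jkb}\,c_{jb}^*a_k+\bar g_{jkb}\,c_{jb}a_k^*\big).\tag{1.1}$$

The $g_{jkb}$ are independent standard complex Gaussians, with expectation $\mathbb E$. They do not depend on time.

The empirical distributions of the $e^j$ and $\omega_k$ converge weakly to smooth probability densities $\rho$ and $\nu$, and all $e^j,\omega_k$ lie in their supports. The support of $\rho$ is a compact set of types. The function $\nu$ is positive exactly on the interior of $I=[\omega_-,\omega_+]$, where $0<5\omega_-<\omega_+$. A transition is *active* if $\nu(\varepsilon_b)>0$.

**Assumption A (Fermi Golden Rule).** For every $e\in\operatorname{supp}\rho$, the active transitions form a connected graph on the levels.

We fix a compact neighborhood $\Omega$ of $\operatorname{supp}\rho$, with smooth boundary, on which this remains true. The next assumption lets photons change frequency.

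**Assumption B (Frequency conversion).** Whenever $x,y\ge\omega_-$ and $x+y\le\omega_+$, there is a type $e$ with $\rho(e)>0$ that has $x$ and $x+y$ among its levels, and each of whose other excited levels has an active transition to a lower level.

Both assumptions can be met with $d=4$. To the levels $0,x,x+y$ add the level $7\omega_-/2$ when $(x,y)$ is near a corner of the triangle, and $x+y+2\omega_-$ otherwise. Then cover the triangle by finitely many small neighborhoods of such types.

### 1.3 Initial states and observables

A *profile* $m=(p,n)$ consists of probability vectors $p(e)$, $e\in\Omega$, and occupation numbers $n(\omega)\ge0$, $\omega\in I$. Its energy and entropy are

$$\mathcal E(m)=\int\rho\sum_\alpha e_\alpha p_\alpha+\int\nu\,\omega n,\qquad S(m)=-\int\rho\sum_\alpha p_\alpha\log p_\alpha+\int\nu\big((1+n)\log(1+n)-n\log n\big).$$

The equilibrium profile $m_\beta=(\pi,n_\beta)$ has $\pi_\alpha\propto e^{-\beta e_\alpha}$ and $n_\beta=(e^{\beta\omega}-1)^{-1}$. Write

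$$\langle f\rangle_\omega=\sum_b\int\rho(e)\,\delta(\omega-\varepsilon_b)f_b(e)\,de,\qquad w_b=2\pi\nu(\varepsilon_b).$$

Einstein's equations $\partial_\tau m=Q(m)$ are

$$\partial_\tau n(\omega)=2\pi\langle J\rangle_\omega,\qquad \partial_\tau p=\sum_bw_bJ_b(1_\gamma-1_\alpha),\qquad J_b=p_\alpha(1+n(\varepsilon_b))-p_\gamma n(\varepsilon_b).\tag{1.2}$$

They conserve $\mathcal E$. Let $d_0(e)$ count the levels with no active downward transition, and put $S_0=\int\rho\log d_0$.

**Assumption C (Initial profile).** The profile $m^0=(p^0,n^0)$ is smooth, $p^0_\alpha>0$, and $S(m^0)>S_0$.

Since $S_0<\log d$, this allows $n^0=0$ with sufficiently hot atoms. We put $E=\mathcal E(m^0)$, define $\beta$ by $\mathcal E(m_\beta)=E$, and let $\bar m(\tau)$ solve (1.2) with $\bar m(0)=m^0$.

The initial state $\varrho_N$ is a product. Atom $j$ is in the state $\operatorname{diag}p^0(e^j)$, and mode $k$ is in the geometric state with mean $n^0(\omega_k)$. With $c=a_k$ or $c=c_{jb}$ evolved by $H_N$, we study

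$$C^>(t,s)=\mathbb E\operatorname{Tr}\varrho_N\,c(t)c^*(s),\qquad C^<(t,s)=\mathbb E\operatorname{Tr}\varrho_N\,c^*(s)c(t).\tag{1.3}$$

A pair of functions $C^\gtrless(r)=\int e^{-ixr}\hat C^\gtrless(dx)$ is *$\beta$-KMS* if the $\hat C^\gtrless$ are finite positive measures and $\hat C^>=e^{\beta x}\hat C^<$.

### 1.4 Results

**Theorem 1.1.** *Let $\lambda\in\mathbb R$. As $N\to\infty$, with $\omega_k\to\omega$ or $e^j\to e$, the functions (1.3) converge to limits $C^\gtrless_\omega$ and $C^\gtrless_{e,b}$. Their equal-time values define a profile $m_\lambda(t)=(p_\lambda(t),n_\lambda(t))$. For continuous $f$,*

$$\mathbb E\operatorname{Tr}\varrho_N\Big(\frac1N\sum_kf(\omega_k)a_k^*(t)a_k(t)-\int\nu f\,n_\lambda(t)\Big)^2\to0,$$

*and likewise for the atomic populations.*

So $m_\lambda(t)$ describes the outcome of a single measurement, for a typical coupling matrix. Our main result is the following.

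**Theorem 1.2.** *Under Assumptions A, B and C there are $\lambda_0,C>0$ such that, for $0<|\lambda|\le\lambda_0$:*

1. *Einstein's equations hold uniformly in time:*
$$\sup_{t\ge0}\|m_\lambda(t)-\bar m(\lambda^2t)\|_\infty\le C\lambda^2.$$
2. *The limits $\lim_{t\to\infty}C^\gtrless_\omega(t+r,t)$ and $\lim_{t\to\infty}C^\gtrless_{e,b}(t+r,t)$ exist. They are all $\beta_\lambda$-KMS with one and the same $\beta_\lambda$, and they depend on $m^0$ only through $E$.*
3. *We have $|\beta_\lambda-\beta|\le C\lambda^2$ and $\|m_\lambda(\infty)-m_\beta\|_\infty\le C\lambda^2$. In particular,*
$$\sup_{\omega\in I}\Big|\lim_{t\to\infty}n_\lambda(t,\omega)-\frac1{e^{\beta\omega}-1}\Big|\le C\lambda^2 .$$

The proof uses a statement on (1.2) alone, which is proved in Appendix A.

**Proposition 1.3.** *Under Assumptions A, B and C, $\bar m(\tau)\to m_\beta$ exponentially fast in every $C^j$ norm.*

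### 1.5 Discussion of the results

Statement 2 is exact at fixed coupling. The KMS condition is the fluctuation-dissipation relation of the interacting system. Planck's formula describes free photons, so a correction as in Statement 3 is to be expected.

The result has limitations. The couplings are of mean-field and rotating-wave type. The limit $N\to\infty$ precedes $t\to\infty$. The threshold $\lambda_0$ depends on $m^0$. Unlike in [9], the photon frequencies are bounded away from zero, since our proof needs a uniform damping rate.

### 1.6 Plan of the proof

For large $N$, each atom and each mode feels the others as a Gaussian bath, whose correlation function solves a fixed point equation $k=\Phi(k)$ (Section 2). Results of this kind for classical spin glasses go back to [3]. We use a hierarchy and the time-stepping argument of Spohn [17].

Section 3 controls one site in its bath for all times. As in [9], we expand around the Markovian limit of Davies [5], on time windows of length of order $\lambda^{-2}$. We replace the cluster expansion by a contraction estimate for states with operator insertions, which resemble the auxiliary states of [19].

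The main difficulty is that $\Phi$ does not improve decay in time. A narrow feature in the photon spectrum is imprinted on the resonant atoms, which imprint it back on the photons. When the feature is as narrow as the line width $\lambda^2$, Einstein's equations do not describe this feedback. In Section 4 we compute it at every scale and find that its gain is less than one. This gives an inequality of Lasota–Yorke type [21], from which Section 5 deduces Theorem 1.2.

Constants $C,c$ may depend on $\rho,\nu,m^0$, but from Section 3 on they never depend on $\lambda$ or on time. We write $\langle r\rangle=1+|r|$.

## 2 From Hamiltonian dynamics to single-site models

### 2.1 One site in a Gaussian bath

We work in the interaction picture. A *site* is an atom or a mode. A *mark* is a left or right multiplication, $\mathcal L(X)$ or $\mathcal R(X)$, attached to a site and a time. For an atom, $X$ is any matrix of norm at most one. For a mode, $X$ is $a$ or $a^*$. A *marking* $\mathfrak m$ is a finite list of marks.

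A *kernel* is a pair $k=(k^>,k^<)$ of locally bounded Borel functions of two times $t,s\ge t_0$. It stands for $\langle\xi(t)\xi^*(s)\rangle$ and $\langle\xi^*(s)\xi(t)\rangle$, where the Gaussian field $\xi$ is coupled through $\lambda(c^*\xi+c\,\xi^*)$. We allow arbitrary complex kernels. For $u<v$ put

$$K_{u,v}=-\lambda^2\Big[\operatorname{ad}c^*\otimes\big(k^>(v,u)\mathcal L(c)-k^<(v,u)\mathcal R(c)\big)+\operatorname{ad}c\otimes\big(k^<(u,v)\mathcal L(c^*)-k^>(u,v)\mathcal R(c^*)\big)\Big].\tag{2.1}$$

The first tensor factor acts at time $v$ and the second at time $u$.

**Atoms.** An atom has one kernel $k_b$ for each transition, and (2.1) is summed over $b$, with $c=c_b$. With $\mathcal T$ denoting time ordering, define

$$V(t,s;\mathfrak m)=\sum_{l\ge0}\frac1{l!}\int_{s<u_i<v_i<t}\mathcal T\Big[\mathfrak m\otimes\bigotimes_{i=1}^lK_{u_i,v_i}\Big]\,d\underline u\,d\underline v.\tag{2.2}$$

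The series converges absolutely. Let $\varrho(t;\mathfrak m)$ be $V(t,t_0;\mathfrak m)$ applied to the diagonal initial state. The later factor in (2.1) is a commutator, so $f(\mathfrak m)=\operatorname{Tr}\varrho(t;\mathfrak m)$ does not depend on $t$ after the last mark.

Let $h_b^>(t,s)$ be $f$ with the marks $\mathcal R(c_b)$ at $t$ and $\mathcal L(c_b^*)$ at $s$. Let $h_b^<(t,s)$ be $f$ with $\mathcal L(c_b)$ at $t$ and $\mathcal R(c_b^*)$ at $s$. Covariance under diagonal unitaries shows that $\varrho(t;\emptyset)$ is a diagonal matrix $p(t)$.

**Modes.** Put $\chi=k^>-k^<$. For $t\ge s$, let $R$ solve

$$\partial_tR(t,s)=-\lambda^2\int_s^t\chi(t,u)R(u,s)\,du,\qquad R(s,s)=1.$$

Let $\tilde R$ solve the same equation with $\chi(u,t)$. Both vanish for $t<s$. With $n^<=n$ and $n^>=1+n$, define

$$h^\gtrless(t,s)=R(t,t_0)\tilde R(s,t_0)\,n^\gtrless(t_0)+\lambda^2\iint R(t,u)\tilde R(s,v)k^\gtrless(u,v)\,du\,dv.\tag{2.3}$$

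For one mark $a$ and one mark $a^*$, let $f$ be $h^>$ or $h^<$, according to the order of the two operators in the trace. Put $f(\emptyset)=1$, and $f=0$ on the other markings with at most two marks.

**Equations of motion.** Let $\mathfrak m^v$ be $\mathfrak m$ with all marks later than $v$ moved to just after $v$. For both kinds of site,

$$f(\mathfrak m)=f(\mathfrak m^{t_0})+\iint_{t_0<u<v}f(\mathfrak m^v\cup K_{u,v})\,du\,dv.\tag{2.4}$$

For a mode, the commutator at $v$ removes one mark, so at most two remain.

For an atom, (2.4) follows by differentiating (2.2) in the time at which the kernel is switched off. For a mode, it follows by differentiating (2.3), together with the fact that $h^>-h^<$ equals $R(t,s)$ for $t\ge s$ and $\tilde R(s,t)$ for $t\le s$. To check this fact for $t\ge s$, split the double integral into $u>v$ and $u<v$ and use the adjoint equations. The result is $\int_{t_0}^s\partial_u[R(t,u)\tilde R(s,u)]\,du$. The other case is symmetric.

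In particular, the occupations obey

$$\dot p=\lambda^2\sum_b\mathcal J_b(1_\gamma-1_\alpha),\qquad\dot n=-\lambda^2\mathcal J,\qquad\mathcal J=\int_{t_0}^t\big[k^>(t,u)h^<(u,t)-k^<(t,u)h^>(u,t)+(t\leftrightarrow u)\big]du.\tag{2.5}$$

### 2.2 The self-consistency equation

From now on $k=(G,\Sigma)$ is a pair of kernels. An atom of type $e$ is given the kernels $e^{i\varepsilon_b(t-s)}G$, and a mode of frequency $\omega$ the kernel $e^{i\omega(t-s)}\Sigma$. With initial profile $m^0$ at $t_0=0$, define

$$\Phi(k)=\Big(\int\nu\,e^{-i\omega(t-s)}h_\omega\,d\omega,\ \sum_b\int\rho\,e^{-i\varepsilon_b(t-s)}h_{e,b}\,de\Big).\tag{2.6}$$

Let $F_N(\mathfrak m)$ be the $\mathbb E$-average of the trace of $\varrho_N$, evolved by (1.1) with the marks $\mathfrak m$ inserted.

**Proposition 2.1.** *$\Phi$ has a unique fixed point $k_\lambda$, and it is continuous. For this kernel, $F_N(\mathfrak m)-\prod_xf_x(\mathfrak m_x)\to0$, where the product is over sites. The convergence is uniform over markings in $[0,t]$ that involve at most $n$ sites and have at most two marks on each mode. Moreover,*

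$$\mathcal E(m_\lambda(t))+U_t(k_\lambda)=E,\qquad U_t(k)=2\lambda^2\operatorname{Im}\int_{t_0}^t\big[G^>(t,s)\Sigma^<(s,t)-G^<(t,s)\Sigma^>(s,t)\big]ds.\tag{2.7}$$

We first deal with the unboundedness of the photons.

**Lemma 2.2.** *If $\mathfrak m$ lies in $[0,t]$, involves $n\geq1$ modes and has at most four marks on each, then $|F_N(\mathfrak m)|\le C(t)^n$, uniformly in $N$.*

*Proof.* By the Cauchy–Schwarz inequality it suffices to bound $\mathbb E\|\Psi\|^2$, where $\Psi(u)$ is the Hilbert–Schmidt operator $\varrho_N^{1/2}$ evolved from the left, with left marks inserted.

Put $W_\mu=\prod_k(1+a_k^*a_k)^{\mu_k}$, the product being over the $n$ modes. Let $y(t)$ be the supremum of

$$8^{-\sum_kl_k}\,\mathbb E\langle\Psi(u),W_\mu\Psi(u)\rangle$$

over $u\le t$ and all left markings with $l_k$ marks on mode $k$, where $l_k+\mu_k\le4$. For fixed $N$, photon moments grow at most polynomially in $|g|t$. Hence $y$ is finite and Gaussian integration by parts is allowed.

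Going backwards across a mark on mode $k$, we raise $\mu_k$ by one. The displayed quantity can only increase in this step. Atomic marks are contractions commuting with $W_\mu$.

Between marks, the time derivative is a sum of $O(nN)$ terms $\lambda N^{-1/2}\mathbb E\,g_{jkb}\langle\Psi,c_{jb}^*[a_k,W_\mu]\Psi\rangle$ and their conjugates, up to phases. Integrating by parts gives another factor $\lambda N^{-1/2}$, a time integral, and one more mark on mode $k$ in one of the two vectors. We have

$$|\langle\phi,[a_k,W_\mu]\psi\rangle|\le C\|W_\mu^{1/2}\phi\|\,\|W_{\mu-1_k}^{1/2}\psi\|,$$

and the same bound holds with $\phi,\psi$ exchanged on the right. We put the lower weight on the vector with the new mark. This gives $y(t)\le C^n+C\lambda^2n\int_0^tu\,y(u)\,du$, and Gronwall's lemma applies. ∎

*Proof of Proposition 2.1 and Theorem 1.1.* On bounded sets of kernels,

$$\sup_{[0,t]^2}|\Phi(k)-\Phi(k')|\le C\int_0^t\sup_{[0,u]^2}|k-k'|\,du.$$

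So there is a unique local fixed point, which can be continued as long as it stays bounded. We work on a compact part of its interval of existence.

Differentiate $F_N(\mathfrak m^v)$ in $v$. This inserts the commutator with the interaction at time $v$, and only terms touching a marked site survive. Integrate each term by parts in its coupling $g_{jkb}$. This inserts the commutator with the adjoint term at a time $u<v$, and leaves the prefactor $\lambda^2/N$.

The terms in which both $j$ and $k$ are marked contribute $O(1/N)$, by Lemma 2.2. In the other terms, a marked site $x$ receives the two factors of (2.1), and a new site $x'$ receives two marks, at $u$ and $v$.

The product $\prod_xf_x$ obeys the same identity up to an error $o(1)$. This follows from (2.4), because $N^{-1}\sum_{x'}f_{x'}$, with its phase, converges to the kernel (2.6).

Let $\delta_n(t)$ be the $\limsup_N$ of the supremum of $|F_N-\prod f_x|$ over the markings in the proposition. We have obtained

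$$\delta_n(t)\le Cn\int_0^t\delta_{n+1}(v)\,dv,\qquad\delta_n(t)\le C_1^n.$$

Suppose that all $\delta_n$ vanish up to time $t_1$. Iteration gives $\delta_n(t)\le C_1^n\binom{n+l-1}{l}(CC_1(t-t_1))^l$. This tends to zero as $l\to\infty$ if $t-t_1<1/(CC_1)$. Repeating the step, we find that all $\delta_n$ vanish.

Lemma 2.2 now bounds $k_\lambda$ on bounded time intervals, so the fixed point is global. Theorem 1.1 is the case of one or two marked sites. Finally, $N^{-1}\mathbb E\operatorname{Tr}\varrho_NH_N$ is conserved and tends to $E$. One integration by parts shows that the interaction energy per atom tends to $U_t(k_\lambda)$. ∎

## 3 Single-site estimates, uniform in time

Define the norms

$$\|k\|_P=\sup_{t,s}\langle t-s\rangle^P|k(t,s)|,\qquad\|k\|_X=\sum_{j\in\mathbb Z}\ \sup_{j\le t-s<j+1}|k(t,s)|.$$

Let $\mathcal K_P$ and $X$ be the corresponding spaces. For a profile $m$, let $\kappa[m]$ be the stationary kernel obtained from (2.6) by setting $h_\omega^\gtrless=n^\gtrless$, $h_{e,b}^<=p_\alpha$ and $h_{e,b}^>=p_\gamma$. Put $\kappa_\beta=\kappa[m_\beta]$.

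We use two *reference kernels* $\bar k$. The first is

$$\bar k(t,s)=\kappa[\bar m(\lambda^2\max(t,s))](t-s),\qquad t_0=0.$$

The second is $\kappa_\beta$, with any $t_0$ and initial profile $m_\beta$. By Proposition 1.3, both are bounded in every $\mathcal K_P$, and the first tends to $\kappa_\beta$. By causality, all estimates below also hold on finite time intervals. Only finitely many values of $P$ are used, and $\lambda$ is always small.

### 3.1 Atoms

Let $M=M_e$ be the Lindblad generator obtained by integrating $\lambda^{-2}\mathcal T[K_{u,v}]$ over $v-u>0$, for the kernel $\kappa_\beta$. On diagonal matrices it generates the Markov chain with rate $w_b(1+n_\beta)$ downwards and $w_bn_\beta$ upwards. This chain is reversible with respect to $\pi$.

The matrices $c_b,c_b^*$ are eigenvectors of $M$ with complex conjugate eigenvalues. Their real part is $-\Gamma_b/2$, where $\Gamma_b$ is the sum of the escape rates from $\alpha$ and $\gamma$. By Assumption A, $e^{\tau M}\to\pi\operatorname{Tr}$ exponentially, uniformly on $\Omega$.

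**Lemma 3.1.** *There are $\eta,C_0>0$ such that the following holds when the kernels $k_b$ are within $X$-distance $\eta$ of those given by $\bar k$.*

1. *$\|\varrho(t;\mathfrak m)\|_1\le CC_0^{|\mathfrak m|}$ for all $t$.*
2. *Let $\varrho'$ belong to another such set of kernels, possibly with another reference and initial state. Suppose that the two sets are bounded in $\mathcal K_P$, $P\ge5$, and agree on $[T,\infty)^2$. If $\mathfrak n$ lies before $T$, while $t$ and $\mathfrak m$ lie after $T+\sigma/\lambda^2$, then*
$$\|\varrho(t;\mathfrak n\cup\mathfrak m)-f(\mathfrak n)\varrho'(t;\mathfrak m)\|_1\le C_PC_0^{|\mathfrak n|+|\mathfrak m|}(1+\sigma)^{3-P}.$$
3. *Let $k=\bar k$, and let $t,\mathfrak m$ lie after $t_0+\sigma/\lambda^2$. Then $\varrho(t;\mathfrak m)$ is within $C_0^{|\mathfrak m|}o(1)$ of the Markovian expression, obtained by starting from $\pi$ and evolving with $e^{\lambda^2uM}$ between marks. Here $o(1)\to0$ as $\sigma\to\infty$ and $\lambda\to0$.*

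*Proof.* Fix $\ell$ with $\|e^{\ell M}-\pi\operatorname{Tr}\|\le1/8$. Consider a window $[s,t]$ of length at most $\ell/\lambda^2$. On it, $\|V(t,s;\mathfrak m)\|\le C_\ell$ for every marking.

Split $\mathfrak m=\mathfrak m_-\cup\mathfrak m_+$ at $s$. Sort the pairs in (2.2) according to whether they cross $s$. This gives

$$\varrho(t;\mathfrak m)=V(t,s;\mathfrak m_+)\varrho(s;\mathfrak m_-)+\sum_{l\ge1}\frac1{l!}\int d\vartheta^{\otimes l}\,V(t,s;\mathfrak m_+\cup\underline v)\,\varrho(s;\mathfrak m_-\cup\underline u).\tag{3.1}$$

Here $\vartheta$ is a complex measure on pairs of marks at times $u<s<v$. Its total variation is at most $C(\lambda^2+\ell\eta)$.

Changing the kernels by $\delta$ changes $V$ on a window by $O(\|\delta\|_X)$. For the kernel $\kappa_\beta$, the same splitting shows that inserting a mark $B$ at time $u$ gives $BV(t,s;\emptyset)+O(\lambda^2\langle t-u\rangle)$. Differentiating (2.2) in $t$ then gives $\partial_tV=\lambda^2MV+O(\lambda^4+\lambda^2\langle t-s\rangle^{-2})$. Therefore

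$$V(t,s;\emptyset)=e^{\lambda^2(t-s)M}+O(\lambda^2+\eta)+o(1)\quad\text{as }\lambda^2(s-t_0)\to\infty.\tag{3.2}$$

For small $\eta,\lambda$, a full window after a fixed kinetic time thus satisfies $\|V-\pi\operatorname{Tr}\|\le1/4$. Up to that time, Statement 1 follows directly from (2.2).

Put $C_0=16C_\ell$, and let $y$ be the supremum of $C_0^{-|\mathfrak m|}\|\varrho(t;\mathfrak m)\|_1$ on a finite time interval. For small $\eta,\lambda$, the sum in (3.1) is at most $yC_0^{|\mathfrak m|}/8$. For the first term there are two cases.

- If the last mark is within $\ell/\lambda^2$ of $t$, we cut just before it. The first term is then at most $yC_0^{|\mathfrak m|}/16$.
- Otherwise we take $s=t-\ell/\lambda^2$. The first term is at most $yC_0^{|\mathfrak m|}/4+|f(\mathfrak m)|$. If $\mathfrak m$ is empty, $f=1$. If not, evaluating $f$ at the last mark gives $|f|\le yC_0^{|\mathfrak m|-1}$.

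Hence $y\le C+y/2$, which is Statement 1.

For Statement 2, let $y(T')$ be the corresponding supremum for the difference, divided by $C_0^{|\mathfrak n|}$, over $t$ and $\mathfrak m$ after $T'\geq T$. The trace of the difference vanishes for $\mathfrak m=\emptyset$. Crossing pairs that start before $T'$ are estimated by Statement 1. Once $T'$ is past the initial stretch, the two cases above give

$$y(T'+a/\lambda^2)\le\tfrac12y(T')+C_P(a-\ell)^{2-P},\qquad a\ge\ell+1.$$

We iterate this about $\log^2\sigma$ times. For Statement 3 we use the same recursion, with the crossing terms and the error in (3.2) as sources. ∎

### 3.2 Modes

Put $\Delta_b=\pi_\gamma-\pi_\alpha>0$ and $\Gamma(\omega)=2\pi\langle\Delta\rangle_\omega$. By Assumption B, $\Gamma\ge c$ on $I$. For the kernel $\kappa_\beta$, the number $\zeta=\int_0^\infty\chi(r)\,dr$ has real part $\Gamma/2$.

**Lemma 3.2.** *For kernels within $X$-distance $\eta$ of the reference, $|h|\le C$. If they are also bounded in $\mathcal K_P$, $P\ge5$, then*

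$$|R(t,s)|+|\tilde R(t,s)|+|h(t,s)|\le C_P(1+\lambda^2|t-s|)^{3-P}.\tag{3.3}$$

*Two such kernels that agree on $[T,\infty)^2$ give functions $h$ that differ there by at most $C(1+\lambda^2(\min(t,s)-T))^{-1}$. For $k=\bar k$, $t\ge s$, and $o(1)$ as in Lemma 3.1,*

$$R(t,s)=e^{-\zeta\lambda^2(t-s)}+o(1),\quad\tilde R(t,s)=e^{-\bar\zeta\lambda^2(t-s)}+o(1),\quad h^\gtrless(s,t)=n_\beta^\gtrless e^{-\bar\zeta\lambda^2(t-s)}+o(1).$$

*Proof.* As in (3.2), $R$ is close to the stated exponential on late windows. We may thus choose $\ell$ so that $|R(t,t')|\le1/8$ for $t'=t-\ell/\lambda^2$ late. Variation of constants gives

$$R(t,s)=R(t,t')R(t',s)-\lambda^2\int_{t'}^tdv\int_s^{t'}du\,R(t,v)\chi(v,u)R(u,s).$$

Multiply by $(1+\lambda^2(t-s))^{P-3}$. For large $\lambda^2(t-s)$, this weight changes by at most a factor $2$ over a window. The double integral is then $O(\lambda^2)$ times the weighted supremum of $R(\cdot,s)$, because $\iint\langle v-u\rangle^{-P}\langle t'-u\rangle^{P-3}<\infty$. This proves (3.3) for $R$, and likewise for $\tilde R$.

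The claims on $h$ follow from (2.3), since $R(t,s)$ depends only on the kernel on $[s,t]^2$. For a perturbation that is only small in $X$, use

$$R(t,s)=\bar R(t,s)-\lambda^2\iint R(t,v)\,\delta\chi(v,u)\,\bar R(u,s),$$

where $\bar R$ belongs to the reference. This bounds first $\lambda^2\int|R(t,s)|\,ds$ and then $\sup|R|$, which suffices in (2.3). ∎

By the two lemmas, for kernels on $\mathbb R^2$ near $\kappa_\beta$ in $\mathcal K_5$, the limit $t_0\to-\infty$ exists. This defines $\Phi$ for such kernels, with the same estimates.

### 3.3 The rate equation

All the quantities above are holomorphic in the kernels and affine in the initial occupation. Since they are bounded on a ball, Cauchy's estimates bound their derivatives on a smaller ball. We use this repeatedly.

For a kernel $k$, let $m(t)$ be the profile formed by the single-site occupations. Let $Q_t[k]m$ be the right-hand side of (2.5), divided by $\lambda^2$, with $h$ replaced by its value at $(t,t)$. It is linear in $k$, and $Q_t[\kappa[m]]m=Q(m)$ when $t_0=-\infty$.

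**Lemma 3.3.** *On a small ball around $\bar k$ in $\mathcal K_9$, we have $\|m(t)\|_{C^3}\le C$ and*

$$\lambda^{-2}\dot m=Q_t[k]m+\mathcal A_t(k),\qquad\Phi(k)(t,s)=\kappa[m(\max(t,s))](t-s)+\mathcal B(k)(t,s).\tag{3.4}$$

*The maps $\mathcal A_t$ and $\mathcal B$ are holomorphic, with $\|\mathcal A_t\|_\infty+\|\mathcal B\|_2\le C\lambda^2$. Their Lipschitz constants are also $O(\lambda^2)$. At a fixed point of $\Phi$,*

$$\lambda^{-2}\dot m=Q(m)+\mathcal C_t(k)+O(\langle t-t_0\rangle^{-2}),\tag{3.5}$$

*where $\mathcal C_t=\mathcal A_t+Q_t[\mathcal B]m$ has the same properties as $\mathcal A_t$.*

*Proof.* By (2.4) and the two lemmas, the derivative of $h$ in its later time is $O(\lambda^2)$, and so is $\dot m$. Hence $h(t,s)$ differs from its equal-time value at $\max(t,s)$ by $O(\lambda^2|t-s|)$. This bounds $\mathcal A_t$.

For $k\in\mathcal K_9$, the map $\omega\mapsto e^{i\omega(t-s)}k$ is $C^3$ with values in $\mathcal K_5$. By Cauchy's estimates, the bounds on $m$ and on this difference therefore hold for three derivatives in $\omega$ or $e$. Three integrations by parts in (2.6) bound $\mathcal B$. Substituting the second equation of (3.4) into the first gives (3.5). ∎

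## 4 Analysis of the map $\Phi$

Write $r=t-s$ and $\varepsilon_b=v_b\cdot e$. The vectors $v_b$ are pairwise linearly independent.

### 4.1 No loss of decay

**Lemma 4.1.** *For each $P\ge5$, $\Phi$ is bounded and holomorphic from a ball around $\bar k$ in $\mathcal K_P$ to $\mathcal K_P$. The radius and the bound do not depend on $\lambda$.*

*Proof.* We treat the atomic component; the other is analogous. By Lemma 3.1, $h_{e,b}(t,s)$ is bounded and holomorphic in the perturbations $(\delta_{b'})$ on a ball of $X$. The reference kernels are smooth $X$-valued functions of $e$. So the $l$-th Taylor coefficient is an $l$-linear form on $X$, bounded by $C^{l+1}$ together with $P$ derivatives in $e$.

Insert $\delta_{b'}=e^{i\varepsilon_{b'}r'}\delta$, and cut $\delta$ into pieces supported in $j\le r'<j+1$. Each piece is $e^{i\varepsilon_{b'}j}$ times a smooth $X$-valued function of $e$, of size $C\|\delta\|_P\langle j\rangle^{-P}$. After $P$ integrations by parts in $e$, the term of order $l$ is bounded by

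$$C^{l+1}\|\delta\|_P^l\sum_{b,b_i,j_i}\Big\langle rv_b-\sum_{i=1}^lj_iv_{b_i}\Big\rangle^{-P}\prod_{i=1}^l\langle j_i\rangle^{-P}.$$

If all $|j_i|\le c|r|/l$, the first factor is at most $C\langle r\rangle^{-P}$. Otherwise some $\langle j_i\rangle^{-P}$ is at most $(Cl)^P\langle r\rangle^{-P}$, and the first factor is summable over this $j_i$. Powers of $l$ are absorbed in $C^l$, so the series converges in $\mathcal K_P$ for small $\|\delta\|_P$. ∎

### 4.2 The principal part of the derivative

Let $D$ be the derivative of $\Phi$ at $\bar k$. We consider $r\ge0$; the other half is obtained by complex conjugation. Write

$$(D\delta)(t,s)=\lambda^2\iint Z(t,s;t',s')\,\delta(t',s')\,dt'ds',\qquad r'=t'-s',\qquad\mathsf a=\lambda^2(t-\max(t',s')).$$

Only $\mathsf a\ge0$ contributes. For the atoms,

$$Z=\sum_{b,b'}\int\rho\,e^{-i\varepsilon_br+i\varepsilon_{b'}r'}Y_{bb'}\,de,$$

where $Y_{bb'}$ is $f$ with the two marks of $h_b$ and the two factors of (2.1). For the modes, $Z=\int\nu\,e^{-i\omega(r-r')}Y\,d\omega$. Differentiating (2.3) gives

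$$(Y\delta)^\gtrless=R(t,t')\tilde R(s,s')\delta^\gtrless-\Big[1_{s'<t'}R(t,t')h^\gtrless(s',s)+1_{t'<s'}h^\gtrless(t,t')\tilde R(s,s')\Big](\delta^>-\delta^<).\tag{4.1}$$

The functions $Y$ decay like a high power of $\mathsf a$. For modes this follows from (3.3). For atoms, the trace of the marked state vanishes after the commutator at $\max(t',s')$. If this commutator precedes $s$, the trace also vanishes after the mark at $s$, since the state is then off-diagonal. So there is a gap of kinetic length at least $\mathsf a/2$ with zero trace, and Lemma 3.1(2) applies.

All derivatives of $Y$ in $e$ or $\omega$ are bounded, by Cauchy's estimates. By interpolation, any fixed number of them are $O((1+\mathsf a)^{-2})$. Integrating by parts, for any fixed $P'$,

$$|Z|\le C(1+\mathsf a)^{-2}\langle r-r'\rangle^{-P'}.\tag{4.2}$$

For the terms with $b\ne b'$, the last factor improves to $(\langle r\rangle+\langle r'\rangle)^{-P'}$.

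For $r'>0$ and $b=b'$, replace $Y$ by its Markovian value from Lemmas 3.1 and 3.2, and set both $\lambda^2r$ and $\lambda^2r'$ equal to $\mathsf r$. This defines the symbols

$$\sigma_A(\omega;\mathsf r,\mathsf a)=2\pi\langle Y^{\rm Markov}_{bb}\rangle_\omega,\qquad(\sigma_F\delta)^\gtrless=2\pi\nu(\omega)e^{-\Gamma(\omega)\mathsf a}\big((1+n_\beta)\delta^<-n_\beta\delta^>\big).\tag{4.3}$$

The second formula follows from (4.1). Let $\sigma$ be the off-diagonal block matrix with these entries. It is smooth and compactly supported in $\omega$, and it decays exponentially in $\mathsf a$, uniformly in $\mathsf r$. Together with its $\omega$-derivatives, it is Lipschitz in $\mathsf r$ in the norm of $L^1(d\mathsf a)$.

On bounded functions of $(t,r)\in\mathbb R^2$, define

$$(\mathcal M\varphi)(t,r)=\int_0^\infty d\mathsf a\int dr'\int\frac{d\omega}{2\pi}\,e^{-i\omega(r-r')}\sigma(\omega;\lambda^2|r|,\mathsf a)\,\varphi(t-\mathsf a/\lambda^2,r').$$

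Put $\varphi_\delta(t,r)=1_{r\ge0}\langle r\rangle^P\delta(t,t-r)$, extended by zero where $\delta$ is not defined.

**Lemma 4.2.** *For each $\epsilon>0$ there are $T_\epsilon,C_\epsilon$ such that, for small $\lambda$ and for $t-r\ge t_0+T_\epsilon/\lambda^2$,*

$$|\varphi_{D\delta}-\mathcal M\varphi_\delta|\le\epsilon\|\delta\|_P+C_\epsilon\|\delta\|_0.\tag{4.4}$$

*Proof.* Choose $r_0$ large. For $|r|\le r_0$, both terms are $O(\|\delta\|_0)$. For $r<-r_0$, the first vanishes and the second is at most $\epsilon\|\delta\|_P$.

Let $r>r_0$. The terms with $b\neq b'$ or $r'<0$ are $O(\|\delta\|_0)$. By (4.2), replacing $\langle r\rangle^P/\langle r'\rangle^P$ by $1$ costs $O(\|\delta\|_P/r_0)$, and large values of $\mathsf a$ contribute little.

For bounded $\mathsf a$ and $r-r'$, all four times are late. Then $Y$ is uniformly close to its Markovian value, and by interpolation so are its derivatives in $e$ or $\omega$. Finally, replacing $\lambda^2r'$ by $\lambda^2r$ costs $O(\lambda^2\|\delta\|_P)$. ∎

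### 4.3 The gain of the feedback loop

**Lemma 4.3.** *There is $\theta<1$ such that $\|\mathcal M^l\|\le Cl^2\theta^{l/2}+C_l\lambda^2$ for all $l\geq1$.*

*Proof.* In $\mathcal M^l$ we may use the same $\mathsf r$ in all factors, at a cost $C_l\lambda^2$. The symbol is then the $l$-fold convolution $\sigma^{*l}$ in $\mathsf a$, and the operator norm is at most

$$C\sup_{\mathsf r}\sum_{i\le2}\iint|\partial_\omega^i\sigma^{*l}|\,d\mathsf a\,d\omega.\tag{4.5}$$

The matrix $\sigma_F$ has rank one. Its range consists of perturbations with $\delta^>=\delta^<$, and it only sees the combination $(1+n)h^<-nh^>$, where $n=n_\beta(\omega)$. So we only need one scalar response $y_b(\mathsf r,\mathsf a)$ of the atom.

For $\delta^>=\delta^<=1$, the pair (2.1) is $-\lambda^2\operatorname{ad}c_b^*\otimes\operatorname{ad}c_b$, acting at $t'$ and $s'$. The first mark turns $\pi$ into $[c_b,\pi]=-\Delta_bc_b$. Note that $1+n=\pi_\gamma/\Delta_b$ and $n=\pi_\alpha/\Delta_b$. There are two time orderings.

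*Case $\mathsf a>\mathsf r$, so that $s'<t'<s<t$.* The state is a multiple of $c_b$ for a time $\mathsf r$, diagonal for a time $\mathsf a-\mathsf r$, and a multiple of $c_b^*$ for a time $\mathsf r$. The phases from the first and last stretches cancel. Since $[c_b^*,c_b]=1_\alpha-1_\gamma$, we get

$$y_b=\Delta_be^{-\Gamma_b\mathsf r}\psi_b(\mathsf a-\mathsf r),\qquad\psi_b(u)=\big((1+n)1_\alpha-n1_\gamma\big)\cdot e^{uM}(1_\alpha-1_\gamma).$$

By reversibility, $\psi_b\ge0$; see (A.1).

*Case $\mathsf a<\mathsf r$, so that $s'<s<t'<t$.* The two off-diagonal stretches now have length $\mathsf a$. The mark at $s$ produces $-(\pi_\gamma1_\gamma-\pi_\alpha1_\alpha)$, and we get

$$y_b=e^{-\Gamma_b\mathsf a}\,(1_\gamma-1_\alpha)\cdot e^{(\mathsf r-\mathsf a)M}(\pi_\gamma1_\gamma-\pi_\alpha1_\alpha).$$

The scalar product is the stationary autocorrelation of $1_\gamma-1_\alpha$. It lies between $0$ and $\pi_\alpha+\pi_\gamma=\Delta_b(1+2n)$.

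Adding the two cases,

$$w_b\int_0^\infty|y_b|\,d\mathsf a\le\Delta_b\Big[e^{-\Gamma_b\mathsf r}\,w_b\!\int_0^\infty\!\psi_b+(1-e^{-\Gamma_b\mathsf r})\frac{w_b(1+2n)}{\Gamma_b}\Big]\le\Delta_b\theta_b,$$

where $\theta_b$ is the larger of the two quantities in this convex combination. The mode contributes the factor $2\pi\nu/\Gamma$, and $\Gamma=2\pi\langle\Delta\rangle_\omega$. So one full loop has $L^1(d\mathsf a)$ norm at most $\langle\Delta_b\theta_b\rangle_\omega/\langle\Delta\rangle_\omega$.

By Lemma A.1, this is at most $\theta<1$, for all $\omega\in I$ and all $\mathsf r$. The derivatives in (4.5) affect at most two factors, which gives the claim. ∎

**Corollary 4.4.** $\|\delta\|_P\le C(\|\delta-D\delta\|_P+\|\delta\|_0)$.

*Proof.* By Lemma 4.3, $1-\mathcal M$ has a uniformly bounded inverse. Fix $\epsilon$ small compared with the reciprocal of this bound. If $t_0=-\infty$, the claim follows from (4.4).

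For $t_0=0$, let $y(\tau)$ be the supremum of $\langle r\rangle^P|\delta|$ over $\lambda^2\min(t,s)\le\tau$. In (4.2) we have $\min(t',s')\le\min(t,s)-\mathsf a/\lambda^2+|r-r'|$. Hence

$$y(\tau)\le\|\delta-D\delta\|_P+C\lambda^2\|\delta\|_P+C\int_0^\tau y.$$

Gronwall's lemma bounds the early part of $\delta$, where $\lambda^2\min(t,s)<T_\epsilon$.

Now apply (4.4) to the late part $\delta'$. In the early region, $\mathcal M\varphi_{\delta'}$ is $O(\lambda^2\|\delta\|_P)$ for $r\ge0$, by the same inequality between times. For $r<0$ it is bounded as in Lemma 4.2. Therefore, everywhere,

$$|(1-\mathcal M)\varphi_{\delta'}|\le(\epsilon+C_\epsilon\lambda^2)\|\delta\|_P+C_\epsilon(\|\delta-D\delta\|_P+\|\delta\|_0).$$

We invert $1-\mathcal M$ and absorb the first term. ∎

## 5 Analysis of the fixed point: Proof of Theorem 1.2

Let $L$ be the linearization of (1.2) at $m_\beta$. By Lemma A.2, we can fix $\ell$ such that

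$$\|e^{\ell L}y\|_\infty\le\tfrac14\|y\|_\infty+C|\mathcal E(y)|\tag{5.1}$$

for every difference $y$ of two profiles.

### 5.1 Einstein's equations for all times

Let $\bar k$ be the first reference kernel. For $k=\bar k$, the first equation of (3.4) is a linear equation for $m$. Up to errors $O(\lambda^2+\langle t\rangle^{-2})$, the profile $\bar m(\lambda^2t)$ solves the same equation, which is exponentially stable at late times. So $\|\Phi(\bar k)-\bar k\|_0\le C\lambda^2$. Interpolating with Lemma 4.1 for $P=20$,

$$\|\Phi(\bar k)-\bar k\|_{10}\le C|\lambda|.\tag{5.2}$$

Put $\delta=k_\lambda-\bar k$, and suppose that $\|\delta\|_{10}\le\eta$ on $[0,T]^2$, for a small fixed $\eta$. By (3.5), $m_\lambda$ solves (1.2) in the time $\tau=\lambda^2t$, with an error whose integral over each unit interval is $O(\lambda^2)$. By (2.7), the difference $y=m_\lambda-\bar m$ has $\mathcal E(y)=O(\lambda^2)$.

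Gronwall's lemma gives $y=O(\lambda^2)$ until $\bar m$ is close to $m_\beta$. Afterwards, as long as $y$ is small, (5.1) and Duhamel's formula give

$$\|y(\tau+\ell)\|_\infty\le\tfrac12\|y(\tau)\|_\infty+C\lambda^2.$$

Thus $\|y\|_\infty\le C\lambda^2$ up to time $T$, and $\|\delta\|_0\le C\lambda^2$ by (3.4).

Corollary 4.4, Lemma 4.1 and (5.2) now give $\|\delta\|_{10}\le C(|\lambda|+\|\delta\|_{10}^2)$. Hence

$$\|k_\lambda-\bar k\|_{10}\le C|\lambda|<\eta/2.\tag{5.3}$$

The norm on $[0,T]^2$ is continuous in $T$ and vanishes at $T=0$. So (5.3) holds for all $T$, and Statement 1 follows.

### 5.2 The thermal fixed point

We now work on $\mathbb R^2$, near $\kappa_\beta$ in $\mathcal K_{10}$. For $|\beta'-\beta|\le|\lambda|$, let $\mathcal S_{\beta'}$ be the closed set of stationary kernels for which both $G$ and $\Sigma$ are $\beta'$-KMS.

**Lemma 5.1.** *For $k\in\mathcal S_{\beta'}$ near $\kappa_\beta$, the pairs $e^{-i\omega r}h_\omega^\gtrless$ and $e^{-i\varepsilon_br}h_{e,b}^\gtrless$ are $\beta'$-KMS. In particular, $\Phi(k)\in\mathcal S_{\beta'}$.*

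*Proof.* For a mode, (2.3) multiplies the Fourier transforms of $k^>$ and $k^<$ by the same factor $\lambda^2|\hat R|^2$.

For an atom, approximate $\hat G^\gtrless$ weakly by finitely many point masses, away from zero and in the KMS ratio. A point mass at $x$ is realized by a thermal oscillator of frequency $|x|$. It enters $\xi$ through its annihilation operator if $x>0$, and through its creation operator if $x<0$. Couple an independent copy of this bath to each transition. The Gibbs state of the coupled system has stationary, $\beta'$-KMS correlation functions.

Expand this Gibbs state together with the dynamics. We obtain the normalized series (2.2), with an additional imaginary time segment $[0,-i\beta']$ at time zero. The series converges absolutely, so the approximation can be removed, and the KMS property persists.

By Hölder's inequality, the resulting marked states are bounded by $C^{|\mathfrak m|}$, even with marks on the segment. They satisfy (3.1), with additional crossing pairs that start on the segment. For a window at time $t$, the weight of these pairs tends to zero as $t\to\infty$, by the Riemann–Lebesgue lemma.

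The recursion for Lemma 3.1(2) therefore shows that the Gibbs correlation functions approach those defined by $t_0=-\infty$. Both are stationary, so they coincide. ∎

For $k\in\mathcal S_{\beta'}$ we have $\dot m=0$, and $Q[k]m_{\beta'}=0$ by detailed balance. The linear part of $Q[k]$ is invertible on differences of profiles. So (3.4) gives

$$m=m_{\beta'}-Q[k]^{-1}\mathcal A(k),\qquad\Phi(k)=\kappa_{\beta'}+\mathcal N(k).\tag{5.4}$$

Here $\mathcal N$ does not depend on $\beta'$. As a map from $\mathcal K_{10}$ to $\mathcal K_0$, it has size and Lipschitz constant $O(\lambda^2)$.

Take $k,k'\in\mathcal S_{\beta'}$ within $O(|\lambda|)$ of $\kappa_\beta$, and put $\delta_i=\Phi^i(k)-\Phi^i(k')$. By (5.4), $\|\delta_i\|_0\le C\lambda^2\|\delta_{i-1}\|_{10}$ for $i\ge1$. Lemmas 4.1 and 4.2 then give

$$\|\delta_{l+1}\|_{10}\le\big(C\|\mathcal M^l\|+C_l(\epsilon+C_\epsilon|\lambda|)\big)\|\delta_0\|_{10}.$$

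We choose $l$, then $\epsilon$, then $\lambda$, so that the factor is at most $1/2$. As in (5.2), $\Phi^{l+1}$ moves $\kappa_{\beta'}$ by $O(|\lambda|)$. So $\Phi^{l+1}$ has a locally unique fixed point $k_{\beta'}\in\mathcal S_{\beta'}$, within $O(|\lambda|)$ of $\kappa_\beta$. By uniqueness, it is also fixed by $\Phi$.

Corollary 4.4 and (5.4) show that $k_{\beta'}$ is Lipschitz in $\beta'$. Its energy, given by the left-hand side of (2.7), is $\mathcal E(m_{\beta'})+O(\lambda^2)$. Since $\partial_\beta\mathcal E(m_\beta)<0$, there is $\beta_\lambda=\beta+O(\lambda^2)$ for which this energy equals $E$.

Call the corresponding kernel $k^*$ and its profile $m^*$. They were constructed from $E$ alone, and $m^*=m_\beta+O(\lambda^2)$.

### 5.3 Convergence as $t\to\infty$

Put

$$d_P=\lim_{T\to\infty}\|(k_\lambda-k^*)1_{[T,\infty)^2}\|_P,\qquad z=\limsup_{t\to\infty}\|m_\lambda(t)-m^*\|_\infty.$$

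Let $k^T$ equal $k_\lambda$ on $[T,\infty)^2$ and $k^*$ on the rest of $\mathbb R^2$. For large $T$, it is within $O(|\lambda|)$ of $\kappa_\beta$ in $\mathcal K_{10}$.

By Lemmas 3.1 and 3.2, the single-site functions of $k^T$ and $k_\lambda$ agree asymptotically as $t,s\to\infty$. In particular, $\Phi(k^T)-k_\lambda$ tends to zero uniformly. It is bounded in $\mathcal K_{10}$, so it also tends to zero with the weight of $\mathcal K_9$. We may therefore apply our Lipschitz estimates to $k^T-k^*$, and then let $t,s\to\infty$ and $T\to\infty$.

By Lemma 4.2 with $P=9$, the function $(1-\mathcal M)\varphi_{k_\lambda-k^*}$ is asymptotically at most $(\epsilon+C|\lambda|)d_9+C_\epsilon d_0$. The kernel of $\mathcal M$ is integrable, so Lemma 4.3 applies to asymptotic suprema as well. Hence $d_9\le Cd_0$. By (3.4), $d_0\le Cz+C\lambda^2d_9$. Together these give

$$d_9\le Cz.\tag{5.5}$$

Now subtract the equations (3.5) for $m_\lambda$ and $m^*$. Both profiles are eventually within $O(\lambda^2)$ of $m_\beta$. By (5.5), their difference $y$ satisfies

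$$\partial_\tau y=Ly+O(\lambda^2z)+o(1).$$

The two solutions have the same energy, so (2.7) and (5.5) give $\mathcal E(y)=O(\lambda^2z)+o(1)$. Duhamel's formula and (5.1) yield $z\le(\frac14+C\lambda^2)z$. Thus $z=0$ and $d_9=0$.

It follows that the single-site functions of $k_\lambda$ converge to those of $k^*$. By Lemma 5.1, these are $\beta_\lambda$-KMS once the free phases are restored. This proves Statements 2 and 3. ∎

## Appendix A: Einstein's equations

This appendix uses only the definitions of $M$, $\Gamma$, $\Gamma_b$, $\Delta_b$, $\psi_b$ and $\theta_b$ from the preceding sections.

### A.1 Linear stability

Call $(e,b)$ *redundant* if the active graph is connected without $b$. For every $\omega\in I$ there is a redundant pair with $\rho(e)>0$ and $\varepsilon_b=\omega$. For interior $\omega$, Assumption B puts $b$ on an active triangle. At the endpoints, $b$ is inactive and Assumption A applies. By compactness, there is $c>0$ with the following property.

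**(R)** For each $\omega\in I$, on a set of $\langle\cdot\rangle_\omega$-measure at least $c$, the transitions $b'\ne b$ with $\nu(\varepsilon_{b'})\ge c$ connect all levels.

**Lemma A.1.** *We have $\psi_b\ge0$ and $\theta:=\sup_{\omega\in I}\langle\Delta_b\theta_b\rangle_\omega/\langle\Delta\rangle_\omega<1$.*

*Proof.* Put $\phi=1_\alpha/\pi_\alpha-1_\gamma/\pi_\gamma$. Then

$$\psi_b(u)=\frac{\pi_\alpha\pi_\gamma}{\Delta_b}\,\phi\cdot e^{uM}(\pi\phi).\tag{A.1}$$

This is a stationary autocorrelation of a reversible chain, so it is nonnegative.

View the chain as an electrical network. The conductance of the edge $b$ is $w_b\pi_\alpha\pi_\gamma/\Delta_b$, and $\int_0^\infty\phi\cdot e^{uM}(\pi\phi)\,du$ is the effective resistance between $\alpha$ and $\gamma$. Their product $w_b\int\psi_b$ is at most $1$, with strict inequality if there is a parallel path.

Also $\Gamma_b\ge w_b(1+2n)$, with strict inequality if $\alpha$ has another active edge. So $\theta_b\le1$, strictly for redundant pairs. The ratio in the lemma is continuous in $\omega$, which finishes the proof. ∎

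**Lemma A.2.** *On differences of profiles, in each $C^j$ norm, $e^{\tau L}y=\mathcal E(y)y_0+O(e^{-c\tau}\|y\|)$ for a fixed smooth $y_0$.*

*Proof.* The linearized equations are

$$\partial_\tau\delta p=M\delta p+\sum_bw_b\Delta_b\,\delta n(\varepsilon_b)(1_\alpha-1_\gamma),\qquad\partial_\tau\delta n=-\Gamma\delta n+2\pi\langle(1+n)\delta p_\alpha-n\delta p_\gamma\rangle_\omega.$$

In the resolvent equation at $z$, with $\operatorname{Re}z>-c$, we eliminate $\delta p$ using the gap of $M$. The terms involving two different transitions are integral operators with smooth kernels, hence compact. The remaining terms multiply $\delta n$ by

$$z+\Gamma(\omega)-2\pi\Big\langle w_b\Delta_b\int_0^\infty e^{-zu}\psi_b(u)\,du\Big\rangle_\omega.$$

For $\operatorname{Re}z\ge0$, this has modulus at least $(1-\theta)\Gamma$. It therefore stays away from zero for $\operatorname{Re}z>-c$, with a smaller $c$. By the analytic Fredholm theorem, the spectrum of $L$ in this half-plane consists of isolated eigenvalues of finite multiplicity.

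Write $\delta p_\alpha=\pi_\alpha\phi_\alpha$ and $\delta n=n(1+n)\phi$. In the scalar product given by the Hessian of $-S$, the operator $L$ is symmetric, with quadratic form

$$-\sum_b\int\rho\,w_b(1+n)\pi_\alpha\,|\phi_\alpha-\phi_\gamma-\phi(\varepsilon_b)|^2.$$

A generalized eigenvector is determined by its component $\delta n$, so none is a null vector of this scalar product. Hence the eigenvalues are real, nonpositive and semisimple.

On the kernel, Assumption B gives $\phi(x+y)=\phi(x)+\phi(y)$ on the triangle. So $\phi(\omega)$ is a multiple of $\omega$, and the kernel is spanned by $\partial_\beta m_\beta$. Since $L$ is bounded and $\mathcal E\circ L=0$, the lemma follows. ∎

### A.2 Proof of Proposition 1.3

The solution is global and smooth, since $p$ stays a probability vector and $\partial_\tau n\le C(1+n)$. For $\tau>0$, all occupations are positive. Conservation of energy bounds $\int\nu n$ and $S$. Put

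$$q=\frac n{1+n},\qquad W=\nu(1+n),\qquad u_b=p_\alpha-q(\varepsilon_b)p_\gamma,\qquad\mathcal D=\sum_b\int\rho\,W(\varepsilon_b)u_b^2.$$

Then

$$\partial_\tau S=\sum_b\int\rho\,w_bJ_b\log\frac{p_\alpha}{qp_\gamma}\ge2\pi\mathcal D.$$

So $\mathcal D$ is integrable, and there are times $\tau_i\to\infty$ with $\tau_i\mathcal D(\tau_i)\to0$.

**Step 1: Convergence in measure at the times $\tau_i$.** Take $(x,y)$ in the open triangle, and consider types near the one given by Assumption B. Every excited level has an active downward transition, so $p_0\ge1/d-C\sum|u_b|$, where the sum is over active transitions. Going around the cycle of levels $0,x,x+y$, we find

$$q(x)q(y)-q(x+y)\to0\quad\text{in }L^1\text{ of the triangle}.\tag{A.2}$$

Pass to a subsequence along which $q$ has a weak limit $\bar q$. Then $\bar q(x)\bar q(y)=\bar q(x+y)$ almost everywhere.

Suppose that $\bar q\not\equiv0$. Since $\omega_+>4\omega_-$, it is positive on a non-null subset of $(2\omega_-,\omega_+)$. It is then positive almost everywhere on some interval $(\omega_-,a)$. The functional equation lets us replace $a$ by $\min(2a,\omega_+)-\omega_-$. Iterating, $\bar q>0$ almost everywhere on $I$.

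Integrating the functional equation against a test function of $y$ shows that $\bar q$ is smooth and positive. Hence $\bar q=e^{-\beta'\omega}$ with $\beta'\ge0$. Integrating (A.2) in the same way shows that $q\to\bar q$ in measure. The energy bound excludes $\beta'=0$.

If instead $\bar q\equiv0$, then $n\to0$ in measure. The photon entropy tends to zero, because it is sublinear in $n$. Also $p_\alpha\to0$ in measure for every level with an active downward transition. This gives $\lim S\le S_0$, contradicting Assumption C.

So $0<\beta'<\infty$. By Assumption A, $p$ converges in measure to the Gibbs weights $\pi$ at $\beta'$.

**Step 2: No energy remains in narrow peaks.** The equation for $p_\alpha$ gives

$$w_bJ_b=-\partial_\tau p_\alpha+\sum_{b'\ne b}O(W(\varepsilon_{b'})).$$

For $b'\ne b$ we have $\int\rho\,\delta(\omega-\varepsilon_b)W(\varepsilon_{b'})\le C\int W\le C$. Integrating $\nu\partial_\tau n=\langle wJ\rangle_\omega$ in time yields

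$$\sup_\omega W(\omega,\tau)\le C(1+\tau).\tag{A.3}$$

Let $Z_i$ be the set where $n(\tau_i)>2n_{\beta'}(\omega_-)+1$. On it, $q\ge\bar q+c$. Fix $\omega\in Z_i$ and consider the atoms in (R). For all but a fraction $o(1)$ of them, uniformly in $\omega$, $q$ is close to $\bar q$ at the other active transitions.

For such an atom, either the connecting transitions have $\sum u_{b'}^2\ge c$, or $p$ is close to $\pi$ and then $|u_b|\ge c$. Integrating over $\omega$ and using (A.3),

$$\mathcal D(\tau_i)\ge c\int_{Z_i}\min(W,1)\,d\omega\ge\frac c{1+\tau_i}\int_{Z_i}\nu n.$$

Hence $n(\tau_i)\to n_{\beta'}$ in $L^1(\nu)$. Conservation of energy gives $\beta'=\beta$.

The relative entropy $S(m_\beta)-S(\bar m(\tau))$ is nonincreasing and tends to zero along $\tau_i$. Its densities $\mathsf h(p|\pi)$ and $\mathsf h(n|n_\beta)$ are comparable to $|p-\pi|^2$ and $(n-n_\beta)^2/(1+n)$. So $n(\tau)\to n_\beta$ in $L^1(\nu)$ as $\tau\to\infty$.

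**Step 3: Uniform convergence.** Define the relative entropy at one frequency,

$$\mathsf H_\omega=\nu(\omega)\mathsf h(n|n_\beta)+\langle\mathsf h(p|\pi)\rangle_\omega.$$

Put $u_b^*=p_\alpha-\bar qp_\gamma$ and $\Lambda_b=\log(p_\alpha/\bar qp_\gamma)$. Then

$$\partial_\tau\mathsf H_\omega=-\Big\langle w_bJ_b\log\frac{p_\alpha}{qp_\gamma}+\sum_{b'\ne b}w_{b'}J_{b'}\Lambda_{b'}\Big\rangle_\omega.$$

For each active transition we have

$$-J\Lambda\le-c(u^*)^2+C|n-n_\beta|.$$

If $\Lambda\ge0$, this follows from $J=(1+n)[u^*-(q-\bar q)p_\gamma]$ and $p_\gamma\Lambda\le C$. If $\Lambda<0$, it follows from $J=(1+n)[(q/\bar q)u^*+(1-q/\bar q)p_\alpha]$ and $p_\alpha|\Lambda|\le1$. In both cases we use $u^*\Lambda\ge(u^*)^2$ and $(1+n)|q-\bar q|\le|n-n_\beta|$. Therefore

$$\partial_\tau\mathsf H_\omega\le-c\mathcal D_\omega+C\|n-n_\beta\|_{L^1(\nu)},\qquad\mathcal D_\omega=\Big\langle W(\omega)u_b^2+\sum_{b'\ne b}\nu(\varepsilon_{b'})(u_{b'}^*)^2\Big\rangle_\omega.$$

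We claim that $\mathcal D_\omega\ge c\min(\mathsf H_\omega,1)$. On the set in (R), the sum over $b'$ controls $|p-\pi|^2$. Since $(q-\bar q)p_\gamma=u_b^*-u_b$, it follows that $\min(W,1)(q-\bar q)^2\le C\mathcal D_\omega$.

If $\mathcal D_\omega$ is small, this forces $W\le C$. Hence $\nu\mathsf h(n|n_\beta)\le CW(q-\bar q)^2\le C\mathcal D_\omega$. In turn, $\langle\nu(\omega)(u_b^*)^2\rangle_\omega\le C\mathcal D_\omega$. Assumption A now gives $\langle|p-\pi|^2\rangle_\omega\le C\mathcal D_\omega$, which proves the claim.

Thus $\mathsf H_\omega\to0$ uniformly in $\omega$. The coefficients of the equation for $n$ in (1.2) then converge uniformly, and $\Gamma\ge c$. So $n\to n_\beta$ uniformly, and consequently $p\to\pi$ uniformly on $\Omega$.

Finally, $y=\bar m-m_\beta$ has zero energy and satisfies

$$\|\partial_\tau y-Ly\|_{C^j}\le C_j\|y\|_\infty\|y\|_{C^j}.$$

Lemma A.2 and Duhamel's formula give exponential decay in every $C^j$. ∎
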